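\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem} \setlist{nosep}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\sgen}[1]{\langle#1\rangle}

\title{Branching planes and the quasiisometric rigidity of Higman's group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Higman's group is quasiisometrically rigid: every finitely generated group quasiisometric to it contains it with finite index. More generally, we consider the groups obtained by arranging $k\ge4$ Baumslag--Solitar groups $\BS(m,n)$, with $|m|\ne|n|$, in a cycle. We show that every coarse embedding between two such groups with the same $k$ is, up to a translation, at bounded distance from an injective homomorphism. This determines their quasiisometry groups and classifies them up to quasiisometry.

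The main step is to show that a coarsely embedded Baumslag--Solitar group stays close to a coset of one of the defining subgroups. The proof relies on the branching of top-dimensional planes, and needs neither a quasiinverse nor any bound on distortion.
\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

A finitely generated group is quasiisometrically rigid if its large-scale geometry determines it up to finite groups. To prove such a statement, one usually finds a family of subspaces that every quasiisometry has to permute, and then recovers the group from the way in which those subspaces meet. In most known cases the subspaces are undistorted, and they are recognised using some form of nonpositive curvature.

The goal of this paper is to prove quasiisometric rigidity for Higman's group
\[
\mathrm{Hig}\,=\,\sgen{a_1,a_2,a_3,a_4 \mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2,\ i\in\Z/4}
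\]
and its generalisations. Here the natural subspaces are the cosets of the Baumslag--Solitar subgroups $\sgen{a_i,a_{i+1}}$. These are enormously distorted, so we are obliged to work with coarse embeddings from the start. As a benefit, the conclusions also hold for coarse embeddings.

\subsection{History and motivation}

Higman introduced his group in 1951 as the first example of an infinite, finitely presented group with no nontrivial finite quotient \cite{higman}. It is the fundamental group of a nonpositively curved square of groups, and so acts on a CAT(0) square complex, which is not locally finite. Martin used that action to prove that every nontrivial endomorphism of $\mathrm{Hig}$ is an automorphism, and to compute the automorphism group \cite{martin}. Horbez--Huang later proved that the generalised Higman groups on at least five generators are superrigid for measure equivalence \cite{horbezhuang}. These are the closest earlier results to ours. As far as we know, quasiisometric rigidity has remained open for every group in the family.

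The building blocks are well understood. Farb--Mosher classified the groups $\BS(1,n)$ up to quasiisometry and showed that their quasiisometry groups are very large \cite{farbmosher}, and Nairne studied quasiisometric embeddings between them \cite{nairne}. Whyte proved that the groups $\BS(m,n)$ with $1<m<n$ are all quasiisometric to one another \cite{whyte}. Thus any rigidity of Higman groups has to come from the way the blocks are assembled.

For symmetric spaces and buildings \cite{kleinerleeb}, and for mapping class groups \cite{bkmm,bowditch}, rigidity is proved by studying top-rank flats in asymptotic cones. Bader--Bensaid--Petyt recently isolated a principle behind such arguments in the setting of CAT(0) cube complexes \cite{bbp}. They call a flat \emph{branching} if it is an intersection of top-rank flats, and they show that enough branching forces an embedding to send flats close to flats, even though the embedding has no quasiinverse. Without branching, the image of a flat may be folded into several pieces.

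We use this principle in a setting where there are no flats to work with. The Cayley complex of a Higman group is two-dimensional, and each Baumslag--Solitar subgroup is a union of planes that branch along horocycles. A single coarsely embedded plane might be folded across many cosets, and we show that branching prevents this. The analytic tools of \cite{bbp} are not available. Indeed, in $\mathrm{Hig}$ the word length satisfies $|a_{i+1}^{2^p}|\le2|a_i^p|+1$, so the generators are more distorted than any fixed tower of exponentials, and the planes do not embed in asymptotic cones. We replace those tools by an isoperimetric estimate.

\subsection{Main results}

Our first statement concerns the original group.

\begin{mthm}\label{mthm:higman}
Every finitely generated group quasiisometric to $\mathrm{Hig}$ has a finite-index subgroup isomorphic to $\mathrm{Hig}$. If it is torsion-free, then it is isomorphic to $\mathrm{Hig}$.
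\end{mthm}

This is a consequence of a result about the following family.

\begin{definition}\label{def:higman}
Let $k\ge4$, and for each $i\in\Z/k$ let $m_i,n_i$ be integers with $1\le m_i<|n_i|$. The \emph{Higman group} with \emph{parameters} $(m_i,n_i)_{i\in\Z/k}$ is
\[
H\,=\,\sgen{a_i,\ i\in\Z/k \mid a_ia_{i+1}^{m_i}a_i^{-1}=a_{i+1}^{n_i},\ i\in\Z/k}.
\]
We write $G_i=\sgen{a_i,a_{i+1}}$ and $\lambda_i=|n_i|/m_i$.
\end{definition}

Any such presentation with nonzero exponents $|m_i|\ne|n_i|$ can be put in this form by inverting generators and relations. Hence these are the groups of \cite{horbezhuang}, together with their analogues on four generators. When there is a second Higman group $H'$, its data are marked with primes.

\begin{mthm}\label{mthm:embedding}
Let $H$ and $H'$ be Higman groups on $k$ and $k'$ generators, and let $f\colon H\to H'$ be a coarse embedding. Then $k'$ divides $k$.

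If $k=k'$, then there exist $x\in H'$ and an injective homomorphism $\theta\colon H\to H'$ such that $d(f(g),x\theta(g))\le D$ for all $g\in H$, where $D$ depends only on $H$, $H'$, and the control functions of $f$. Moreover, there exist $\delta\in\Z/k$ and positive integers $\rho_i$ such that
\[
\theta(a_i)=(a'_{i+\delta})^{\rho_i}\quad\text{and}\quad\lambda_i=(\lambda'_{i+\delta})^{\rho_i}\qquad\text{for all }i.
\]
\end{mthm}

We do not decide what happens when $k$ is a proper multiple of $k'$. That case cannot arise for quasiisometries.

Each rotation of $\Z/k$ that preserves the parameters defines an automorphism of $H$. Let $\hat H$ be the semidirect product of $H$ with this finite cyclic group. It acts on $H$ by isometries.

\begin{mcor}\label{mcor:rigid}
Let $H$ be a Higman group.
\begin{enumerate}
\item Every coarse embedding $H\to H$ is at bounded distance from a unique element of $\hat H$. In particular it is a quasiisometry, and the quasiisometry group of $H$ is $\hat H$.
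\item Every finitely generated group quasiisometric to $H$ admits a homomorphism to $\hat H$ with finite kernel and finite-index image.
\item A Higman group is quasiisometric to $H$ if and only if its parameters are a cyclic permutation of those of $H$.
\end{enumerate}
\end{mcor}

The first item is a coarse counterpart of Martin's theorem on endomorphisms. The second is the quasiisometric counterpart of the theorem of Horbez--Huang, and it includes the case $k=4$. Most of our work goes into the following statement.

\begin{mthm}\label{mthm:vertex}
Let $H$ be a Higman group, let $1\le m<|n|$, and let $f\colon\BS(m,n)\to H$ be a coarse embedding. There is a unique coset $gG_i$ that contains the image of $f$ in a finite neighbourhood. The size of the neighbourhood can be bounded in terms of the two groups and the control functions of $f$.
\end{mthm}

\subsection{Strategy and main tools in the proofs}\label{subsec:strategy}

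The Cayley complex of $\BS(m,n)$ is a product of a tree and a line. We consider the planes in it that consist of two horoballs glued along a horocycle. The image of such a plane $\Pi$ under a coarse embedding is a locally finite 2--cycle in the Cayley complex of $H$. It is cut into pieces by the cosets $gG_i$. We call the set of edges along which the pieces are glued the \emph{seam}. The seam is made of straight segments, which end at \emph{corners}. To prove Theorem~\ref{mthm:vertex}, we show in three steps that the seam is empty.

\smallskip\noindent\textbf{Step 1.}
For a finite 2--chain, the length of the seam is at most polynomial in the perimeter and the logarithm of the area. This uses nonpositive curvature of the polygon of groups, together with the fact that each generator is the stable letter of one of the two subgroups $G_i$ containing it.

\smallskip\noindent\textbf{Step 2.}
The plane $\Pi$ contains regions of exponential area and linear perimeter, and thanks to branching we can move these to any height. By Step~1, the seam is therefore too sparse to travel far in the horizontal direction. It can only escape to infinity through two bottlenecks of bounded size, one in each horoball. This gives a bound on the number of corners that does not depend on $\Pi$.

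\smallskip\noindent\textbf{Step 3.}
A nonempty seam with finitely many corners contains a straight ray, which must climb one of the horoballs. Switching to another branch high up in that horoball keeps the existing corners and creates a new one. This is incompatible with Step~2.

\smallskip\noindent\textbf{Concluding.}
Horocycles are intersections of planes, so they are also preserved. It follows that a coarse embedding between Higman groups can be perturbed so that it sends cosets of the generators into cosets of the generators. The defining relations then force it to be affine on each such coset.

\subsection*{Outline of the article}

\begin{itemize}
\item Section~\ref{sec:prelim} recalls the geometry of Baumslag--Solitar groups and Higman groups.
\item Section~\ref{sec:planes} describes the images of planes and horocycles.
\item Section~\ref{sec:seams} defines seams and carries out Step~1.
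\item Section~\ref{sec:branching} carries out Steps~2 and~3.
\item Section~\ref{sec:theorems} contains the proofs of the results stated above.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Groups carry the left-invariant word metrics given by their presentations, and $A^{+r}$ denotes the $r$--neighbourhood of a subset $A$. All chains are cellular, with coefficients in $\Z/2$, and may be infinite unless stated otherwise. We identify a chain $c$ with the set of its cells, and write $|c|$ for their number. Infinite chains will only be used in locally finite complexes.

\subsection{Coarse embeddings}

A map $f$ of metric spaces is a \emph{coarse embedding} if there are nondecreasing \emph{control functions} $\eta_\pm$, tending to infinity, such that
\[
\eta_-(d(x,y))\,\le\, d(f(x),f(y))\,\le\,\eta_+(d(x,y))\qquad\text{for all }x,y.
\]
We call a constant \emph{uniform} if it depends only on the groups and control functions under consideration. We use three standard facts.
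\begin{itemize}
\item The inclusion of a finitely generated subgroup is a coarse embedding. Thus, for subsets of a coset, uniform closeness in the subgroup is equivalent to uniform closeness in the ambient group.
\item A coarse embedding $\Z\to\Z$ is a quasiisometry with uniform constants. In particular, its image is uniformly coarsely dense.
\item If $P$ and $Q$ are subgroups of a finitely generated group, then $(xP)^{+r}\cap(yQ)^{+r}$ lies in a finite neighbourhood of $xPx^{-1}\cap yQy^{-1}$. See \cite[Lem.~2.2]{msw}.
\end{itemize}

\subsection{Baumslag--Solitar groups}

The following description can be found in \cite{farbmosher,whyte}. Let $1\le m<|n|$, and write
\[
G\,=\,\BS(m,n)\,=\,\sgen{t,a\mid ta^mt^{-1}=a^n},\qquad\lambda=|n|/m>1.
\]
We call the cosets of $\sgen a$ \emph{horocycles} and the cosets of $\sgen t$ \emph{vertical lines}. The horocycles are the vertices of the Bass--Serre tree $T$, and we write $\tau(g)=g\sgen a\in T$. Horocycles that are adjacent in $T$ are at uniformly bounded Hausdorff distance in $G$.

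The \emph{height} $h\colon G\to\Z$ is the homomorphism with $h(t)=1$ and $h(a)=0$. It descends to $T$, where each vertex has $|n|\ge2$ neighbours above it and $m$ below it. The group $G$ also acts on $\R$, by $a(x)=x+1$ and $t(x)=\frac nmx$. The \emph{horizontal coordinate} of $g$ is $s(g)=g(0)$. We have
\[
s(gt)=s(g)\qquad\text{and}\qquad s(ga)=s(g)+\big(\tfrac nm\big)^{h(g)}.
\]
Hence $g$ is determined by $\tau(g)$ and $s(g)$, and if $d(x,y)\le r$, then
\begin{equation}\label{eq:coords}
d_T(\tau(x),\tau(y))\le r,\qquad|h(x)-h(y)|\le r,\qquad|s(x)-s(y)|\le r\lambda^{h(x)+r}.
\end{equation}

The coordinates $(\tau,s)$ identify the Cayley 2--complex $B$ of $G$ with $T\times\R$. Over each edge of $T$ lies a \emph{strip}, which is a biinfinite row of 2--cells. Consecutive cells of a strip share a $t$--edge, and no other 2--cell contains that edge. If the lower horocycle of a strip has height $u$, then each of its cells spans an interval of length $|n|\lambda^u$ in the horizontal coordinate. Note that every 2--cycle in $B$ is a union of strips.

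\begin{definition}[Planes and valleys]
For a biinfinite geodesic $\ell\subseteq T$, the \emph{plane} $\Pi_\ell$ is the union of the strips over $\ell$. We regard it both as a subcomplex and as a 2--cycle. We call $\ell$ a \emph{valley} if it is the union of two ascending rays with a common initial vertex, called the \emph{base} of $\ell$.
\end{definition}

\subsection{Higman groups}

Let $H$ be a Higman group on $k$ generators. Let $X$ be the polygonal complex whose vertices are the cosets $gG_i$, whose edges are the cosets $g\sgen{a_i}$, and whose faces are the elements $g\in H$, with incidence given by reverse inclusion. We think of each cell of $X$ also as a subset of $H$. The vertex $gG_i$ has \emph{type} $i$, and the cosets $g\sgen{a_i}$ are called \emph{lines}.

The group $H$ comes from a polygon of groups with vertex groups $\BS(m_i,n_i)$, infinite cyclic edge groups, and trivial face group. Since $\sgen t\cap\sgen a$ is trivial in $\BS(m,n)$, the links of the vertices have girth at least four. The theory of nonpositively curved complexes of groups \cite[Thm~II.12.28]{bh} therefore gives the following; see also \cite{martin,horbezhuang}.
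\begin{itemize}
\item The map $\BS(m_i,n_i)\to G_i$ given by $t\mapsto a_i$ and $a\mapsto a_{i+1}$ is an isomorphism.
\item The complex $X$ is CAT(0) when each face is a regular right-angled $k$--gon, Euclidean if $k=4$ and hyperbolic otherwise.
\end{itemize}
In particular, two vertices of $X$ are joined by at most one edge. Also, $H$ is torsion-free, because finite subgroups fix points of $X$.

The line $g\sgen{a_{i+1}}$ is a horocycle in $gG_i$ and a vertical line in $gG_{i+1}$. We orient the corresponding edge of $X$ from $gG_i$ to $gG_{i+1}$.

\begin{lemma}\label{lem:diagrams}
There is a constant $A_X$ such that $|\kappa|\le A_X|\partial\kappa|^2$ for every finite 2--chain $\kappa$ in $X$. Every embedded closed edge-path of length $k$ in $X$ is the boundary of a face.
\end{lemma}

\begin{proof}
The complex $X$ is simply connected and satisfies the $C(4)$--$T(4)$ conditions, so closed edge-paths satisfy a quadratic isoperimetric inequality \cite[\S V.6]{ls}. Decomposing $\partial\kappa$ into closed paths, we find a 2--chain of the required size with boundary $\partial\kappa$. It equals $\kappa$, because $X$ is contractible and two-dimensional.

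For the second statement, take a reduced disc diagram for the path, with $N\ge1$ faces. It is a topological disc whose interior vertices have degree at least four. Let $\nu_x\ge1$ be the number of face corners at a boundary vertex $x$. The combinatorial Gauss--Bonnet formula, with all angles equal to $\frac\pi2$, gives $\sum_x(2-\nu_x)\ge4+N(k-4)\ge k$. There are $k$ boundary vertices, so $\nu_x=1$ for all $x$. Thus consecutive boundary edges lie in the same face of the diagram, and the path bounds that face.
\end{proof}

Next we describe the coarse intersections of cosets. The underlying description of fixed sets also appears in \cite{martin,horbezhuang}.

\begin{lemma}\label{lem:intersections}
Let $v$ and $w$ be distinct vertices of $X$, and let $r\ge0$.
\begin{enumerate}
\item The set $v^{+r}\cap w^{+r}\subseteq H$ lies in a finite neighbourhood of a cyclic subgroup.
\item If $w^{+r}$ contains a horocycle of $v$, then there is an oriented edge from $v$ to $w$.
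\item There exists $r'$ such that, for all $g\in H$, the set $\bigcap_i(gG_i)^{+r}$ lies in the $r'$--ball about $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nontrivial element of $H$ fixes no interior point of a face, so its fixed set is a convex subgraph of $X$. Hence the subgroup fixing both $v$ and $w$ is either trivial or contained in the stabiliser of an edge, which is cyclic. This gives the first item. The third holds because $\bigcap_iG_i$ fixes a face and so is trivial.

In the situation of the second item, some $\gamma\ne1$ fixes both $w$ and an edge leaving $v$. As an element of the stabiliser of $v$ it has height zero, so it preserves no vertical line of $v$. That is, it fixes no edge entering $v$. Now let $v_1$ be the endpoint of any edge leaving $v$ that is fixed by $\gamma$. In the stabiliser of $v_1$ the element $\gamma$ has nonzero height, so it preserves no horocycle of $v_1$. It preserves only one vertical line of $v_1$, because such a line must lie over the axis of $\gamma$ in the Bass--Serre tree, and its horizontal coordinate must be the unique fixed point of $\gamma$ in $\R$. Thus the fixed set of $\gamma$ is a union of edges leaving $v$, and it contains $w$.
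\end{proof}

\section{Images of planes and of their intersections}\label{sec:planes}

In this section we represent the image of a plane by a 2--cycle, and deduce that coarse embeddings between Baumslag--Solitar groups preserve horocycles.

Let $Y$ be the Cayley 2--complex of a Higman group or of a Baumslag--Solitar group, and let $f$ be a coarse embedding of $G=\BS(m,n)$ in that group. Extend $f$ to a chain map $f_\#$ from $B$ to $Y$ by sending edges to geodesic paths, and then filling the images of the boundaries of 2--cells. Since $Y$ is simply connected and cocompact, we can arrange that the image of each cell has uniformly bounded size and lies uniformly close to the images of its vertices. As $f$ is proper, $f_\#$ is also defined on infinite chains.

The following is a version of the basic property of the support sets of Bestvina--Kleiner--Sageev \cite{bks}; see also \cite{huang}. We write $f(\Pi)$ for the image of the vertex set of $\Pi$.

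\begin{lemma}\label{lem:support}
There is a uniform $D$ such that the following holds for every plane $\Pi\subseteq B$. The cycle $f_\#\Pi$ is contained in $f(\Pi)^{+D}$. If $f_\#\Pi$ is partitioned into 2--cycles $z_j$, then $f(\Pi)\subseteq z_j^{+D}$ for some $j$.
\end{lemma}

\begin{proof}
The first statement is clear. Let $N\subseteq Y$ be the smallest subcomplex that contains the $f_\#$--images of all cells of $\Pi$. For each vertex $y\in N$, choose a vertex $q(y)\in\Pi$ whose image is uniformly close to $y$. Adjacent vertices of $N$ have uniformly close $q$--images, and $qf$ is uniformly close to the identity.

By \eqref{eq:coords}, a subset of $\Pi$ of bounded diameter in $B$ lies in a contractible subcomplex of $\Pi$ of bounded diameter, namely a stack of finite rows of cells. We can therefore extend $q$ to a chain map $q_\#$ from $N$ to $\Pi$, and construct a chain homotopy $P$ between $q_\#f_\#$ and the identity in degrees zero and one, both with uniformly bounded displacement. For each 2--cell $Q$ of $\Pi$, the chain $Q+q_\#f_\#Q+P\partial Q$ is a finite 2--cycle in a plane, so it vanishes. Summing over $Q$ gives $q_\#f_\#\Pi=\Pi$.

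Each $q_\#z_j$ is a 2--cycle in $\Pi$, so it is either $0$ or $\Pi$. Their sum is locally finite and equals $\Pi$, so $q_\#z_j=\Pi$ for some $j$. Every vertex of $\Pi$ is then uniformly close to the $q$--image of a vertex of $z_j$, as required.
\end{proof}

In the language of \cite{bbp}, horocycles are branching: each is an intersection of three planes. The next lemma exploits this in the same way as Farb--Mosher do for quasiisometries \cite{farbmosher}.

\begin{lemma}\label{lem:horocycles}
If $f\colon G\to G'$ is a coarse embedding between Baumslag--Solitar groups as above, then the image of each horocycle is at uniformly bounded Hausdorff distance from a horocycle.
\end{lemma}

\begin{proof}
Let $L$ be a horocycle, and let $x\in L$. Choose three rays leaving the vertex $L\in T$ in distinct directions. Taken in pairs, they define planes $\Pi_1,\Pi_2,\Pi_3$, and any point that is uniformly close to all three planes is uniformly close to $L$.

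Each $f_\#\Pi_j$ is a union of strips. By Lemma~\ref{lem:support}, it contains a horocycle $L_j'$ that passes within $D$ of $f(x)$, and $L'_j\subseteq f(\Pi_j)^{+D}$. The three horocycles $L'_j$ are at uniformly bounded Hausdorff distance from one another. Hence every point of $L_1'$ is uniformly close to every $f(\Pi_j)$, and therefore to $f(L)$. This defines a coarse embedding $L_1'\to L$. Its image is uniformly coarsely dense, so $f(L)$ also lies in a uniform neighbourhood of $L'_1$.
\end{proof}

\section{Seams and corners}\label{sec:seams}

Here we carry out Step~1 of Section~\ref{subsec:strategy}. Let $C$ be the Cayley 2--complex of a Higman group $H$. Each vertex $v$ of $X$ spans a subcomplex $C_v\subseteq C$, which is a copy of the Cayley complex of a Baumslag--Solitar group. Every 2--cell lies in exactly one $C_v$, so a 2--chain $c$ is partitioned into chains $c_v\subseteq C_v$. Let $c^i$ be the sum of the $c_v$ over all $v$ of type $i$. The subcomplexes $C_v$ of a given type are pairwise disjoint.

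\begin{definition}[Seam]
For a 2--chain $c$ in $C$, let $\sigma_i(c)$ be the set of edges of $\partial c^i$ that are labelled $a_i$. The \emph{seam} of $c$ is $\sigma(c)=\sum_i\sigma_i(c)$. Equivalently, it is the set of all edges that occur as $t$--edges in some $\partial c_v$.
\end{definition}

Let $\gamma_i$ be the set of edges of $\partial c$ labelled $a_i$. Such edges lie only in cells of types $i-1$ and $i$. Hence
\begin{equation}\label{eq:seam}
\partial c^i\,=\,\sigma_i(c)+\sigma_{i+1}(c)+\gamma_{i+1},\qquad\text{and so}\qquad\partial\sigma_i(c)+\partial\sigma_{i+1}(c)\,=\,\partial\gamma_{i+1}.
\end{equation}

\begin{definition}[Corners]
If $c$ is a 2--cycle, then \eqref{eq:seam} shows that the set $\partial\sigma_i(c)\subseteq H$ is independent of $i$. Its elements are the \emph{corners} of $c$.
\end{definition}

Thus, on every line, the corners of a cycle are exactly the points at which the seam starts or stops. A finite subset $\kappa\subseteq H$ can also be viewed as a 2--chain in $X$. Its boundary in $X$, which we denote by $\partial_X\kappa$, is the set of lines that contain an odd number of points of $\kappa$.

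\begin{lemma}\label{lem:cycles}
Let $c$ be a 2--cycle in $C$. If $\sigma(c)$ is empty, then every $c_v$ is a cycle. If $\sigma(c)$ is nonempty and $c$ has finitely many corners, then $\sigma(c)$ contains an infinite subray of some line.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{eq:seam}. For the second, let $\kappa$ be the set of corners, and suppose that the seam contains no such ray. Since $\kappa$ is finite, the seam has only finitely many edges in each line, so each line contains an even number of corners. Thus $\partial_X\kappa=0$, and $\kappa$ is empty by Lemma~\ref{lem:diagrams}. A finite 1--chain in a line with no boundary is empty, so $\sigma(c)$ is empty.
\end{proof}

We now turn to finite chains. The following lemma expresses the fact that vertical lines do not fellow-travel.

\begin{lemma}\label{lem:flaring}
Let $c$ be a nonempty finite 2--chain in $B$. If the $t$--edges of $\partial c$ are contained in $N$ vertical lines, then there are at most $N^2(1+\log_\lambda|c|)$ of them.
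\end{lemma}

\begin{proof}
In each strip, $c$ is a union of maximal finite rows of cells, and the $t$--edges of $\partial c$ are the ends of these rows. The two ends of a row lie on distinct vertical lines. Fix two of the $N$ lines, with horizontal coordinates $s_1$ and $s_2$. Each has a single edge between heights $u$ and $u+1$, so they bound at most one row between those heights. Such a row has $|s_1-s_2|/(|n|\lambda^u)$ cells. This number lies between $1$ and $|c|$, which is possible for at most $1+\log_\lambda|c|$ values of $u$. The lemma follows by summing over pairs of lines.
\end{proof}

\begin{proposition}\label{prop:seam}
There is a constant $A_H$ such that every finite 2--chain $c$ in $C$ satisfies
\[
|\sigma(c)|\,\le\,A_H\,|\partial c|^4\log(2+|c|).
\]
\end{proposition}

\begin{proof}
Let $V$ be the set of vertices of $\partial c$, so that $|V|\le2|\partial c|$, and let $\kappa=\partial\sigma_1(c)$. By \eqref{eq:seam}, every $\partial\sigma_i(c)$ agrees with $\kappa$ outside $V$. A line labelled $a_i$ contains an even number of points of $\partial\sigma_i(c)$. Hence every line in $\partial_X\kappa$ meets $V$, and $|\partial_X\kappa|\le k|V|$. Lemma~\ref{lem:diagrams} gives $|\kappa|\le A_Xk^2|V|^2$.

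Every line that contains an edge of $\sigma_i(c)$ contains a point of $\partial\sigma_i(c)\subseteq\kappa\cup V$. The seam is therefore contained in $N\le k(|\kappa|+|V|)$ lines, and $N$ is at most a constant multiple of $|\partial c|^2$. Each of these lines is vertical in exactly one $C_v$. If $N_v$ of them are vertical in $C_v$, then $\sum_vN_v^2\le N^2$. Applying Lemma~\ref{lem:flaring} to each nonempty $c_v$ and summing completes the proof.
\end{proof}

\section{Branching and the removal of seams}\label{sec:branching}

Throughout this section, $f\colon G\to H$ is a coarse embedding of $G=\BS(m,n)$ in a Higman group. For a valley $\ell\subseteq T$ we write $\sigma(\ell)=\sigma(f_\#\Pi_\ell)$, and we refer to the corners of $f_\#\Pi_\ell$ as the corners of $\ell$. Our aim is Proposition~\ref{prop:empty}, which states that $\sigma(\ell)$ is always empty.

\subsection{Seams are sparse}

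We first assign coordinates to the edges of $C$ that could lie in a seam. Fix a uniform $R_0$ such that, for every 2--cell $Q$ of $B$, the chain $f_\#Q$ lies within $R_0$ of the image of each vertex of $Q$. Call an edge $e$ of $C$ \emph{visible} if it lies within $R_0$ of $f(x_e)$ for some $x_e\in G$. Fix such a point for each visible edge, and let $\tau_e$, $h_e$, and $s_e$ be its coordinates. Since $f$ is a coarse embedding, there is a uniform integer $R\ge1$ with the following properties.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} For every 2--chain $c$ in $B$, all edges of $\sigma(f_\#c)$ are visible. Whether a visible edge $e$ belongs to $\sigma(f_\#c)$ depends only on those cells of $c$ whose vertices all lie within $R$ of $x_e$.
\item\label{L2} If two visible edges $e$ and $e'$ share a vertex, then $d(x_e,x_{e'})\le R$.
\end{enumerate}
In particular, whether $e\in\sigma(\ell)$ depends only on the intersection of $\ell$ with the $R$--ball about $\tau_e$, and if $e\in\sigma(\ell)$ then this intersection is nonempty.

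\begin{lemma}\label{lem:sparse}
There is a uniform $A$ such that the following holds for every valley $\ell$, all integers $u$ and $j\ge1$, and every $s_0\in\R$. At most $Aj^5$ edges $e\in\sigma(\ell)$ satisfy
\begin{equation}\label{eq:box}
u-j\le h_e\le u\qquad\text{and}\qquad|s_e-s_0|\le\lambda^u.
\end{equation}
\end{lemma}

\begin{proof}
Let $u_0=u-j-R-1$. Suppose first that the base of $\ell$ has height at least $u_0$. Let $J$ be the interval with centre $s_0$ and radius $(1+R\lambda^R)\lambda^u$. Let $c$ consist of those cells of $\Pi_\ell$ that lie at heights at most $u+R$ and whose range of horizontal coordinates meets $J$. By \ref{L1} and \eqref{eq:coords}, every edge of $\sigma(\ell)$ that satisfies \eqref{eq:box} belongs to $\sigma(f_\#c)$.

The chain $c$ consists of at most $2(j+2R+1)$ rows of cells, in consecutive strips. A row whose lower horocycle has height $u'$ covers $J$ and overshoots each end of $J$ by at most $|n|\lambda^{u'}$. Summing a geometric series shows that $|c|$ is at most a uniform multiple of $\lambda^j$. Along a horocycle shared by two rows, including the one at the base, the boundaries of the rows cancel except for a uniformly bounded number of edges at each end. The two top rows have uniformly bounded length. Hence $|\partial c|$ is at most a uniform multiple of $j$. The same bounds, with larger constants, hold for $|f_\#c|$ and $|\partial f_\#c|$. Proposition~\ref{prop:seam} now bounds $|\sigma(f_\#c)|$ by a uniform multiple of $j^5$.

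If the base of $\ell$ is lower than $u_0$, then we use branching to raise it. Let $\alpha_1,\alpha_2\subseteq\ell$ be the two ascending rays that start at height $u_0$. Since $|n|\ge2$, each $\alpha_p$ is one half of a valley $\ell_p$ whose base has height $u_0$. Suppose that $e\in\sigma(\ell)$ satisfies \eqref{eq:box}. The $R$--ball about $\tau_e$ lies strictly above height $u_0$, so it meets some $\alpha_p$ but does not contain its initial vertex. As $T$ is a tree, this ball has the same intersection with $\ell_p$ as with $\ell$. Thus $e\in\sigma(\ell_p)$, and we can apply the first case to $\ell_1$ and $\ell_2$.
\end{proof}

\subsection{Bounding the number of corners}

Let $\sigma^u(\ell)$ be the subgraph of $C$ formed by the edges $e\in\sigma(\ell)$ with $h_e\le u$.

\begin{lemma}\label{lem:components}
There is a uniform integer $p\ge1$ such that, for every valley $\ell$ and every integer $u$, any two edges $e,e'$ in the same component of $\sigma^u(\ell)$ satisfy $|s_e-s_{e'}|\le\lambda^{u+p}$. In particular, all components of $\sigma^u(\ell)$ are finite.
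\end{lemma}

\begin{proof}
Choose $p$ large enough that
\[
AR\lambda^R\sum_{i\ge0}\lambda^{-i}(i+p)^5\,<\,\lambda^p,
\]
which is possible because the left-hand side is polynomial in $p$. If the statement fails for $e$, then there is a shortest sequence $e=e_0,\dots,e_q$ of edges of $\sigma^u(\ell)$ in which consecutive terms share a vertex and $|s_{e_q}-s_e|>\lambda^{u+p}$. The edges $e_0,\dots,e_{q-1}$ are distinct, and their horizontal coordinates are within $\lambda^{u+p}$ of $s_e$.

By Lemma~\ref{lem:sparse}, applied with $u+p$ in place of $u$, at most $A(i+p)^5$ of them have height $u-i$. By \ref{L2} and \eqref{eq:coords}, passing from such an edge to the next one changes the horizontal coordinate by at most $R\lambda^{u-i+R}$. Summing over $i\ge0$ gives $|s_{e_q}-s_e|<\lambda^{u+p}$, a contradiction.

The heights of the edges of $\sigma(\ell)$ are bounded below, so finiteness follows from another application of Lemma~\ref{lem:sparse}.
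\end{proof}

\begin{proposition}\label{prop:corners}
There is a uniform bound on the number of corners of a valley.
\end{proposition}

\begin{proof}
Let $Z$ be a finite set of corners of a valley $\ell$. Choose $u$ so large that each point of $Z$ is an endpoint of an edge $e\in\sigma^u(\ell)$ with $|s_e|\le\lambda^u$. Let $K$ be the union of the components of $\sigma^u(\ell)$ that meet $Z$. By Lemma~\ref{lem:components}, it is finite, and its edges satisfy $|s_e|\le\lambda^u+\lambda^{u+p}$.

Call an edge of $\sigma(\ell)$ an \emph{exit} if it is not in $K$ but has an endpoint in $K$. By \ref{L2} and \eqref{eq:coords}, there is a uniform integer $p'\ge R$ such that every exit $e$ satisfies $u<h_e\le u+p'$ and $|s_e|\le\lambda^{u+p'}$. According to Lemma~\ref{lem:sparse}, there are at most $N=A(p')^5$ exits.

Let $\kappa$ be the set of corners of $\ell$ that lie in $K$, and let $E$ be a line that contains no exit. Every edge of $\sigma(\ell)$ in $E$ with an endpoint in $K$ belongs to $K$. Hence $\kappa\cap E$ is the boundary of the finite 1--chain formed by the edges of $K$ in $E$, and so it has even cardinality. This shows that $|\partial_X\kappa|\le N$. Lemma~\ref{lem:diagrams} gives $|Z|\le|\kappa|\le A_XN^2$.
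\end{proof}

\subsection{Creating corners}

We can now carry out Step~3 of Section~\ref{subsec:strategy}.

\begin{proposition}\label{prop:empty}
The seam of every valley is empty.
\end{proposition}

\begin{proof}
Suppose not. By Proposition~\ref{prop:corners}, among the valleys with nonempty seam there is one, $\ell$, with the greatest number of corners. By Lemma~\ref{lem:cycles}, the seam $\sigma(\ell)$ contains the edges $e_1,e_2,\dots$ of a ray in some line. Lemma~\ref{lem:components} shows that the heights $h_{e_j}$ are unbounded. Hence there is an ascending ray $\alpha\subseteq\ell$ and a subsequence of the $e_j$ along which $\tau_{e_j}$ stays within $R$ of $\alpha$ and $h_{e_j}\to\infty$.

Let $\mathcal E$ be the finite set consisting of $e_1$ and all visible edges incident to corners of $\ell$. Choose a vertex of $\alpha$, other than the base of $\ell$, whose height exceeds $h_e+R$ for every $e\in\mathcal E$. Let $\ell'$ be a valley obtained from $\ell$ by replacing the part of $\alpha$ above this vertex by an ascending ray with a different first edge. Such a ray exists because $|n|\ge2$.

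By \ref{L1}, the seams $\sigma(\ell)$ and $\sigma(\ell')$ agree on $\mathcal E$. Thus every corner of $\ell$ is a corner of $\ell'$, and $e_1\in\sigma(\ell')$. On the other hand, far enough along our subsequence the $R$--ball about $\tau_{e_j}$ misses $\ell'$, so $e_j\notin\sigma(\ell')$. There is therefore an index $i$ with $e_i\in\sigma(\ell')$ and $e_{i+1}\notin\sigma(\ell')$. The common vertex of $e_i$ and $e_{i+1}$ is a corner of $\ell'$ but not of $\ell$. This contradicts the choice of $\ell$.
\end{proof}

\section{The rigidity theorems}\label{sec:theorems}

We now prove the results stated in the introduction. We begin with Baumslag--Solitar subgroups, then pass to coarse embeddings of Higman groups, and finish with quasiisometries.

\subsection{Baumslag--Solitar groups in Higman groups}

\begin{proof}[Proof of Theorem~\ref{mthm:vertex}]
Let $\ell$ be a valley, and let $c=f_\#\Pi_\ell$. By Proposition~\ref{prop:empty} and Lemma~\ref{lem:cycles}, every $c_v$ is a cycle. Lemma~\ref{lem:support} therefore provides a vertex $v_\ell$ of $X$ such that $f(\Pi_\ell)$ lies in a uniform neighbourhood of the coset $v_\ell$.

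Let $\alpha\subseteq T$ be an ascending ray, and let $\Pi_\alpha$ be the union of the horocycles over it. We claim that $f(\Pi_\alpha)$ cannot lie in finite neighbourhoods of two distinct vertices of $X$. Otherwise, Lemma~\ref{lem:intersections} would give a coarse embedding $\Pi_\alpha\to\Z$. The images of all horocycles of $\Pi_\alpha$ would be coarsely dense with a common constant, which is impossible because there are such horocycles arbitrarily far apart.

Every ascending ray $\alpha$ lies in a valley $\ell$, and the claim shows that $v_\ell$ depends only on the endpoint of $\alpha$ in $\partial T$. Two distinct ascending rays from the same vertex have tails that form a valley, so they determine the same vertex of $X$. Adjacent vertices of $T$ are the initial points of ascending rays with a common tail. Since $T$ is connected, $v_\ell$ is independent of $\ell$. The planes over valleys cover $G$, which proves existence. Uniqueness follows from the claim.
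\end{proof}

\subsection{From cosets to homomorphisms}

Let $f\colon H\to H'$ be a coarse embedding of Higman groups, with polygonal complexes $X$ and $X'$. By Theorem~\ref{mthm:vertex}, for each vertex $v\in X$ there is a unique vertex $\hat f(v)\in X'$ such that $f(v)$ lies in a uniform neighbourhood of $\hat f(v)$. Thus $f|_v$ is uniformly close to a coarse embedding $v\to\hat f(v)$ of Baumslag--Solitar groups, to which Lemma~\ref{lem:horocycles} applies.

\begin{lemma}\label{lem:edges}
If there is an oriented edge from $v$ to $w$ in $X$, then there is an oriented edge from $\hat f(v)$ to $\hat f(w)$ in $X'$.
\end{lemma}

\begin{proof}
Let $E$ be the line joining $v$ to $w$. It is a horocycle of $v$, so $f(E)$ is at uniformly bounded Hausdorff distance from a horocycle $L'$ of $\hat f(v)$. Since $E\subseteq w$, the horocycle $L'$ lies in a finite neighbourhood of $\hat f(w)$. By Lemma~\ref{lem:intersections}, it suffices to show that $\hat f(w)\ne\hat f(v)$.

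Suppose that they are equal, and let $L$ be a horocycle of $w$ that meets $E$. Then $f(L)$ is at uniformly bounded Hausdorff distance from a horocycle of $\hat f(v)$. That horocycle passes uniformly close to $L'$, so $f(L)$ is at uniformly bounded Hausdorff distance from $L'$. But $E$ is a vertical line in $w$, so there are such horocycles $L$ arbitrarily far from one another. This is impossible for a coarse embedding.
\end{proof}

\begin{proposition}\label{prop:lines}
The integer $k'$ divides $k$. If $k=k'$, then there exist $\delta\in\Z/k$ and a map $F\colon H\to H'$, uniformly close to $f$, such that $F(g\sgen{a_i})\subseteq F(g)\sgen{a'_{i+\delta}}$ for all $g\in H$ and all $i$.
\end{proposition}

\begin{proof}
The boundary of a face of $X$ is an oriented cycle of length $k$. By Lemma~\ref{lem:edges}, its image is a closed oriented path of length $k$ in $X'$. The type increases by one along each oriented edge, so $k'$ divides $k$.

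Suppose that $k=k'$. Since the 1--skeleton of $X$ is connected, $\hat f$ shifts all types by the same amount $\delta$. The image of the boundary of a face $g$ visits each type once, so it is embedded. By Lemma~\ref{lem:diagrams}, it bounds a face $F(g)\in H'$. The point $f(g)$ is uniformly close to each of the $k$ cosets $\hat f(gG_i)=F(g)G'_{i+\delta}$, so it is uniformly close to $F(g)$ by Lemma~\ref{lem:intersections}. Finally, if two faces share the edge from $v$ to $w$, then their images share the unique edge from $\hat f(v)$ to $\hat f(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:embedding}]
By Proposition~\ref{prop:lines}, it remains to consider the case $k=k'$ and to show that $F$ is a translate of a homomorphism of the stated form. Write $b_i=a'_{i+\delta}$ and $\mu_i=\lambda'_{i+\delta}$. Define integers $\varphi_i(g,p)$ by
\[
F(ga_i^p)\,=\,F(g)\,b_i^{\varphi_i(g,p)}.
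\]
The maps $\varphi_i(g,\cdot)\colon\Z\to\Z$ fix $0$ and are coarse embeddings with common control functions. Hence there exists $M\ge1$ such that, for all $i$, $g$, and $p$,
\begin{equation}\label{eq:qi}
\frac{|p|}M-M\,\le\,|\varphi_i(g,p)|\,\le\,M|p|+M.
\end{equation}

Fix $i$, and abbreviate $t=a_i$, $a=a_{i+1}$, $m=m_i$, and $n=n_i$. For $j\ge0$ and $q\ge1$ we have $gt^ja^{m^jq}=ga^{n^jq}t^j$. Evaluating $F$ on this element in two ways gives
\[
b_i^{\varphi_i(g,\,j)}\;b_{i+1}^{\varphi_{i+1}(gt^j,\,m^jq)}\,=\,b_{i+1}^{\varphi_{i+1}(g,\,n^jq)}\;b_i^{\varphi_i(ga^{n^jq},\,j)}.
\]
This is an equation in the Baumslag--Solitar group $G'_{i+\delta}$. Comparing the absolute values of the horizontal coordinates of the two sides, we find that, for all large $q$,
\begin{equation}\label{eq:ratio}
\mu_i^{\varphi_i(g,j)}\,=\,\frac{|\varphi_{i+1}(g,n^jq)|}{|\varphi_{i+1}(gt^j,m^jq)|}.
\end{equation}

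We use this identity twice. First, letting $q\to\infty$ and applying \eqref{eq:qi} shows that its left-hand side lies between $M^{-2}\lambda_i^j$ and $M^2\lambda_i^j$. Setting $\rho_i=\log\lambda_i/\log\mu_i>0$, we deduce that
\begin{equation}\label{eq:affine}
\varphi_i(g,j)\,=\,\rho_ij+O(1)
\end{equation}
for all $j\ge0$, with an error that is bounded independently of $g$ and $j$. The same holds for negative $j$, because $\varphi_i(g,-j)=-\varphi_i(ga_i^{-j},j)$.

Second, \eqref{eq:affine} holds for every index, and in particular for $i+1$. Hence the right-hand side of \eqref{eq:ratio} converges to $\lambda_i^j$ as $q\to\infty$. Taking $j=1$ gives $\varphi_i(g,1)=\rho_i$ for all $g$. Thus $\rho_i$ is a positive integer, $\lambda_i=\mu_i^{\rho_i}$, and $F(ga_i)=F(g)b_i^{\rho_i}$.

It follows that $\theta(g)=F(1)^{-1}F(g)$ is a homomorphism with $\theta(a_i)=b_i^{\rho_i}$. It is a coarse embedding, so its kernel is finite. Since $H$ is torsion-free, $\theta$ is injective. We can take $x=F(1)$.
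\end{proof}

\subsection{Quasiisometries}

\begin{proof}[Proof of Corollary~\ref{mcor:rigid}]
Suppose that Higman groups $H$ and $H'$ coarsely embed in each other. Theorem~\ref{mthm:embedding} shows that $k=k'$. Applied to a coarse embedding $f\colon H\to H'$, it also shows that $\prod_i\lambda_i\ge\prod_i\lambda_i'$, with equality only if every $\rho_i$ is $1$. The reverse inequality holds by symmetry. Hence the homomorphism $\theta$ associated with $f$ is an isomorphism with $\theta(a_i)=a'_{i+\delta}$. By Britton's lemma, $m_i$ is the least positive integer $p$ for which $a_ia_{i+1}^pa_i^{-1}\in\sgen{a_{i+1}}$, and $n_i$ is then determined. Thus $(m_i,n_i)=(m'_{i+\delta},n'_{i+\delta})$ for all $i$. This proves the nontrivial direction of the third item.

Taking $H'=H$ shows that every coarse embedding $H\to H$ is uniformly close to an element of $\hat H$. If an element of $\hat H$ is at bounded distance from the identity, then it fixes every vertex of $X$, by the uniqueness in Theorem~\ref{mthm:vertex}. It therefore fixes every face and is trivial. This proves the first item.

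Finally, let $\phi\colon\Gamma\to H$ be a quasiisometry, with quasiinverse $\bar\phi$. For $\gamma\in\Gamma$, the maps $g\mapsto\phi(\gamma\bar\phi(g))$ are quasiisometries of $H$ with common constants. By the first item, each is uniformly close to a unique element $\pi(\gamma)\in\hat H$, and uniqueness implies that $\pi$ is a homomorphism. The orbit map $\gamma\mapsto\pi(\gamma)\cdot1$ is at bounded distance from $\phi$, so it is proper and has coarsely dense image. Hence $\pi$ has finite kernel and finite-index image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:higman}]
Let $\Gamma$ be quasiisometric to $\mathrm{Hig}$. Corollary~\ref{mcor:rigid} gives a homomorphism $\pi\colon\Gamma\to\mathrm{Hig}\rtimes\Z/4$ with finite kernel $N$ and finite-index image. The group $\mathrm{Hig}$ has no proper finite-index subgroup \cite{higman}, so the image of $\pi$ contains it. If $\Gamma$ is torsion-free, then $N$ is trivial and the image contains no nontrivial rotation, so $\Gamma\cong\mathrm{Hig}$.

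In general, let $\Gamma_1$ be the centraliser of $N$ in $\pi^{-1}(\mathrm{Hig})$. It has finite index in $\Gamma$, so $\pi(\Gamma_1)=\mathrm{Hig}$, and $\Gamma_1$ is a central extension of $\mathrm{Hig}$ by a finite abelian group. The abelianised relators of $\mathrm{Hig}$ form a basis of $\Z^4$, so its presentation complex is acyclic. It follows that $H_1(\mathrm{Hig};\Z)$ and $H_2(\mathrm{Hig};\Z)$ vanish, and hence every central extension of $\mathrm{Hig}$ splits. Thus $\Gamma_1$ contains a copy of $\mathrm{Hig}$ with finite index.
\end{proof}

\end{document}
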